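\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{question*}{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
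\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title[Automorphisms of the free skew field]
{Automorphisms of the free skew field\\ on two generators are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free skew field on two
generators and prove that its automorphisms are products of inner and
elementary ones. Over $\mathbb C$, its outer automorphism group is
therefore the plane Cremona group.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

In two variables, generators are known for the automorphism groups of
the polynomial ring (Jung and van der Kulk), of the rational function
field (Noether and Castelnuovo), and of the free associative algebra
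(Czerniakiewicz \cite{Cz} and Makar-Limanov \cite{ML}). The remaining
case is the free skew field of Amitsur and Cohn \cite{Am,Co1}, whose
automorphism group is often called the noncommutative Cremona group.
Usnich \cite{Us} proved that plane Cremona transformations lift to
noncommuting variables, uniquely up to conjugation. Iyudu and Shkarin
\cite{IS} proved Kontsevich's periodicity conjecture for a particular
noncommutative birational map. Automorphisms of finite order are
studied in \cite{DV,Po}. To our knowledge it has remained open whether
the free skew field has automorphisms other than the evident ones.

We begin by listing these. Let $k$ be an algebraically closed field of
characteristic zero, and let $D$ be the free skew field over $k$ on
$x,y$. The \emph{elementary} automorphisms send $(x,y)$ to
\[
(y,x),\qquad (x,y^{-1}),\qquad (x,\,fy+g)
\quad\text{with } f\in k(x)^\times,\ g\in k(x).
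\]
An automorphism is \emph{tame} if it is a product of elementary and
inner automorphisms. For example, let $z_0,z_1,z_2$ be a basis of
$k+kx+ky$. Then $(x,y)\mapsto(z_1z_0^{-1},z_2z_0^{-1})$ is tame,
because $PGL_3(k)$ is generated by the affine maps and
$(x,y)\mapsto(x^{-1},yx^{-1})$.

\begin{maintheorem}\label{thmA}
Every $k$-algebra automorphism of $D$ is tame.
\end{maintheorem}

Together with Usnich's theorem, this determines the group modulo inner
automorphisms.

\begin{maintheorem}\label{thmB}
If $k=\mathbb C$, then $\Out(D)$ is isomorphic to the plane Cremona
group $\Aut_{\mathbb C}\mathbb C(x,y)$.
\end{maintheorem}

The commutator $xy-yx$ is invertible in $D$, so one cannot let the
variables commute. Even the existence of a natural map from $\Aut(D)$
to the Cremona group is therefore not evident.

Our terminology comes from Ceken, Palmieri, Wang and Zhang \cite{CPWZ}.
They observe that the discriminant of an algebra over its center is
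preserved by every automorphism. If the discriminant is
\emph{dominating}, a comparison of degrees then forces the automorphism
to be affine. Their construction needs a trace and a large center,
and the center of $D$ is $k$.

\begin{question*}
What takes the place of a dominating discriminant in $D$?
\end{question*}

The discriminant of an order measures its ramification. We measure
ramification by a homological number $\disc(N)$, defined for modules
$N$ over certain finite-dimensional algebras, the \emph{models} of $D$.
An automorphism carries a generic line to a module $S$ over each model,
its \emph{transform}. The discriminant \emph{dominates} $S$ with weight
$\lambda$ if, up to correction terms,
$\dim\Hom(S,N)\le\lambda\disc(N)$ for all $N$
[Definition \ref{defdom}]. The weight is a normalized degree of the
automorphism, and is $1/3$ for a projective linear map.

\begin{maintheorem}\label{thmC}
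If the discriminant dominates a transform with weight $\lambda$, then
$\lambda\le 2/5$.
\end{maintheorem}

In contrast with \cite{CPWZ}, domination often fails, and most of the
work lies in finding all the ways in which it can fail. Some of these
give an elementary substitution that lowers the degree. Three others
have no commutative counterpart, and we exclude them by applying
Theorem \ref{thmC} in a different model.

The induction follows the Noether--Fano and Sarkisov method \cite{Cor}.
The description of $D$ through quivers is due to Schofield \cite{Sc1},
and is related to the derived category construction in \cite{Us}. The
two exceptional modules in Section \ref{secplane} are the elementary
Kronecker modules of Ringel \cite{Ri}.

Section \ref{secmodels} introduces models and transforms. In Section
\ref{secdisc} we define the discriminant and prove Theorem \ref{thmC}.
Sections \ref{secplane} and \ref{secfibred} give criteria for
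domination. Theorem \ref{thmA} is proved in Section \ref{secproof}.
Section \ref{seccomments} contains the proof of Theorem \ref{thmB}, an
example and a question.

\section{Models of the free skew field}\label{secmodels}

Modules are left modules, and $\otimes$ means $\otimes_k$. Let $K$ be
an algebraic closure of $k(t_0,t_1)$. A subscript $K$ denotes extension
of scalars, and an object over $K$ is \emph{constant} if it is defined
over $k$. A \emph{frame} is the image of $(x,y)$ under an automorphism
of $D$. It is \emph{tame} if the automorphism is tame. We write $(x,y)$
for whichever frame is under discussion.

We use the following standard facts; see \cite[Chapter 7]{Co2} and
\cite[Chapter 4]{Sc1}. Put $A=k\langle x,y\rangle$.
\begin{enumerate}
\item[(F1)] $D$ is a universal localization of $A$. In particular,
$\End_A(D)$ consists of the right multiplications and
$\Ext^1_A(D,D)=0$.
\item[(F2)] Every element of $D$ is an entry of $L^{-1}c$, where $L$ is
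an invertible matrix with entries in $k+kx+ky$ and $c$ is a column over
$k$. Consequently every square matrix over $D_K$ is stably associated
to a square matrix with entries in $K+Kx+Ky$.
\item[(F3)] $D_K$ embeds in the free skew field $\widetilde D$ over $K$.
\end{enumerate}

\begin{definition}\label{defmodel}
A \emph{model} is a finite-dimensional $k$-algebra $R$ of finite global
dimension with an $(R,D)$-bimodule $V$, finite-dimensional over $D$,
such that $\End_R(V)=D$, $\Ext^1_R(V,V)=0$, and $V$ has injective
dimension at most $1$ over $R$.
\end{definition}

Put $V^*=\Hom_D(V,D)$. Since $\Ext^i_R(-,V)$ is dual to
$\Tor_i^R(V^*,-)$, the module $V^*$ has flat dimension at most $1$, and
$V^*\Lo_RV=D$. Let $\chi$ be the Euler form on dimension vectors, and
write $\hom$ for $\dim\Hom$. Set
\[
d(N)=-\chi(N,V),\qquad \sigma(N)=\chi(V,N),\qquad
\kappa=d+\sigma,\qquad \chi_T=\chi(T,-).
\]
Thus $d(N)=\dim_D\Tor_1(V^*,N)-\dim_D V^*\otimes_RN$. We write
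$\bar d(N)$ and $\bar\sigma(N)$ for the maxima of $d$ and $\sigma$ on
the submodules of $N$.

A module $N$ is \emph{acyclic} if $V^*\Lo_RN=0$. As in \cite{Ki}, a
nonzero finite-dimensional module is \emph{stable} if $d$ vanishes on
it and is negative on its nonzero proper submodules. A
finite-dimensional $R_K$-module $N$ is \emph{null} if
$\widetilde D\Lo_{D_K}(V^*\Lo_RN)=0$. Since $\Tor_1$ is left exact, a
submodule of a null module has $d\le0$, with equality exactly when it
is null. So the null modules form an abelian subcategory whose simple
objects are stable. Constant null modules are acyclic.

The dimension vectors of the submodules of a module do not change on
passing from $k$ to $K$. It follows that
\begin{equation}\label{vanish}
\Hom(S,N_K)=0\quad\text{if $S$ is stable and not constant, and }
\bar d(N)=0.
\end{equation}
Indeed, a nonzero map would embed $S$ in the largest submodule of $N_K$
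with $d=0$. This submodule is constant, and so are its stable factors.

We use only the models in the next two examples.

\begin{example}\label{explane}
The \emph{plane model} of a frame is the Kronecker quiver with three
arrows $a_0,a_1,a_2\colon N_1\to N_0$. The module $V$ has $D$ at both
vertices, and the arrows act as $1,x,y$. The representations with $a_0$
invertible are closed under extensions and form a category equivalent
to that of $A$-modules. So this is a model by (F1). If
$(\dim N_1,\dim N_0)=(a,b)$, then $d=2a-b$ and $\sigma=a-2b$.

An $m\times m$ matrix $L=L_0+L_1x+L_2y$ over $A_K$ that is invertible
over $\widetilde D$ presents a null module $S_L$ of dimension $(m,2m)$.
Here $V^*\Lo S_L$ is the $D_K$-module presented by $L$, and
$\Hom(S_L,N)$ and $\Ext^1(S_L,N)$ are the kernel and cokernel of
$\sum L_i\otimes a_i$.
\end{example}

\begin{example}\label{exfibred}
Let $C$ be $\PP^1$ or a disjoint union of two copies of $\PP^1$. The
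tilting bundle $\cO\oplus\cO(1)$ identifies the derived category of
$\PP^1$ with that of the quiver $X_1\rightrightarrows X_0$. The
finite-dimensional representations become the objects
$\cM\oplus\cL[1]$, where $\cM$ is a globally generated sheaf and $\cL$
is a vector bundle without sections.

Fix a globally generated bundle $\cE$ on $C$. Consider pairs
$N=(W,\cN)$ consisting of a vector space and a representation, with a
map $W\otimes\cE\to\cN$. These are the modules over a
finite-dimensional algebra $R$, and there are exact triangles
\begin{equation}\label{triangle}
\RHom(N,N')\to\Hom(W,W')\oplus\RHom(\cN,\cN')\to\RHom(W\otimes\cE,\cN').
\end{equation}
There are three \emph{fibred models} of this form.
\begin{enumerate}
\item \emph{Ruled.} Here $C=\PP^1$ has function field $k(x)$, and
$\cE=\cE_1\oplus\cE_2=\cO(e)\oplus\cO$ with $e\ge0$. We take $V=(D,D)$,
where the second $D$ is a $k(x)$-module and an element $(f,g)$ of the
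generic fibre $k(x)^2$ of $\cE$ acts as $f+gy$. This is a model by
(F1) and \eqref{triangle}.
\item \emph{Conic.} Here $C=\PP^1$ and $\cE=\cO$.
\item \emph{Split.} Here $C=C_1\sqcup C_2$ and
$\cE=\cE_1\oplus\cE_2=\cO_{C_1}\oplus\cO_{C_2}$.
\end{enumerate}
In (1) and (3) put $T=(k,\cE_2)$. In (3) put $T'=(k,\cE_1)$. In (2)
put $E=(H^0(\cO(1)),\cO(1))$. The algebra $R$ is hereditary except in
(1) with $e\ge2$.

The following three embeddings have images closed under extensions,
namely perpendicular categories \cite{GL}. They carry $V$ to $V$. This
defines $V$ in (2) and (3) and shows that these are models.
\begin{enumerate}
\item[(a)] The plane model embeds in the ruled model with $e=1$ as
$T^\perp$, the category where $W\to X_1$ is bijective. The arrow $a_2$
becomes $W\to X_0$.
\item[(b)] The plane model embeds in the conic model by $W=N_0$,
$X_1=N_1\oplus N_1$, $X_0=N_0\oplus N_1$, with arrows
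$\left(\begin{smallmatrix}0&a_2\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}a_0&a_1\\0&1\end{smallmatrix}\right)$. The
image is $E^\perp$, the category where $W\subset X_0$ and
$X_1\to(X_0/W)^2$ is bijective.
\item[(c)] The ruled model with $e=0$ is the quiver
$W\rightrightarrows X_0\leftleftarrows X_1$, which is symmetric in $x$
and $y$. It embeds in the split model as $(T\oplus T')^\perp$, the
category where both arrows leaving $W$ are bijective.
\end{enumerate}
In each fibred model $V=(D,\cV)$, where $\cV$ is a sheaf of finite
length over $D$. Put $\rho(\cN)=\chi(\cN,\cV)$. This is the rank in
(1), twice the rank in (2), and the sum of the ranks in (3). Then
$\rho(\cE)=2$ and $d(N)=\dim W-\rho(\cN)$.

On each component let $F=(0,\cO_c)$, where $c$ is the zero of the first
arrow. The modules $T,T',E,F$ are stable and acyclic. In the three
cases, \eqref{triangle} gives
\begin{equation}\label{kappa}
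\kappa=2\chi_T+(e+2)\chi_F,\qquad
\kappa=\chi_E+3\chi_F,\qquad
\kappa=\chi_T+\chi_{T'}+2\chi_{F_1}+2\chi_{F_2}.
\end{equation}
\end{example}

In a plane model, call a finite-dimensional submodule $B\subset V^n$
\emph{full} if $V^n/B$ is acyclic.

\begin{lemma}\label{lemfull}
The following hold in a plane model.
\begin{enumerate}
\item The submodule $P\subset V$ generated by $1\in V_1$ is full, and
is projective of dimension $(1,3)$.
\item If two full submodules contain a common full submodule, then
their sum is full.
\item Every finite subset of $V^n$ lies in a full submodule.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $V^*\Lo-$ turns $P\to V$ into an isomorphism, which gives
(1). The image of a map between acyclic modules is acyclic, since
$\Tor_1$ is left exact and $\Tor_0$ is right exact. This gives (2).
With $L$ and $c$ as in (F2), the column $L^{-1}c$ defines a map from
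the constant acyclic module $S_L$ to $V/P$. The images of these maps
span $V/P$, which gives (3).
\end{proof}

A \emph{torsion module} is a $D_K$-module presented by a square matrix
that is invertible over $\widetilde D$. By (F2), in any plane model
these are the modules $V^*\Lo N$ with $N$ null. A \emph{moving line} is
an element $\ell\in K+Kx+Ky$ that is not proportional to an element of
$D$. Put $X_\ell=D_K/D_K\ell$.

\begin{lemma}\label{lemline}
Let $\ell$ and $\ell_1$ be moving lines in the same frame.
\begin{enumerate}
\item Every nonzero map from a torsion module to $X_\ell$ is surjective.
\item $\Hom(X_{\ell_1},X_\ell)$ is $K$ if $\ell_1\in K\ell$, and is
zero otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=V\otimes_DV^*$. By Lemma \ref{lemfull}, $\Lambda/R$ is a
union of finite-dimensional acyclic modules. Tensor it with the
presentation of $S_\ell$. We find that the kernel and cokernel of
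$S_\ell\to\Lambda\otimes_RS_\ell=V\otimes_DX_\ell$ are unions of null
modules with constant stable factors. The kernel is zero, because
$S_\ell$ is stable and not constant.

A map $V^*\otimes N\to X_\ell$ corresponds to a map
$N\to V\otimes_DX_\ell$. If $N$ is null, its image is null, so it
either contains $S_\ell$ or meets it in zero. In the first case the
original map is surjective. In the second case the image is acyclic,
and the original map is zero. This proves (1). For $N=S_{\ell_1}$ the
image lies in $S_\ell$, which proves (2).
\end{proof}

From now on we fix an arbitrary frame $(x',y')$, which we want to show
is tame. Let $(R',V')$ be its plane model, and put
\[
\ell'=t_0+t_1x'+y',\qquad X=X_{\ell'}.
\]

\begin{definition}
A \emph{transform} in a model $(R,V)$ is a stable $R_K$-module $S$ with
$V^*\Lo_RS\cong X$.
\end{definition}

\begin{lemma}\label{lemtransform}
\begin{enumerate}
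\item Every plane model has a transform. More precisely, if
$V^*\Lo N\cong X$, then some stable factor of $N$ is a transform.
\item No transform is defined over a subfield of transcendence degree
at most $1$ over $k$.
\item Consider one of the embeddings \textup{(a), (b), (c)}, with image
$(\bigoplus E_i)^\perp$, and let $S$ be a transform in the smaller
model. Then there is an exact sequence
\[
0\to\widetilde S\to S\to\textstyle\bigoplus E_{i,K}^{\mu_i}\to0,
\qquad \mu_i=\hom(S,E_{i,K}),
\]
in which $\widetilde S$ is a transform in the larger model.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such an $N$ exists by (F2), and it is null. A filtration with
stable factors gives a chain of torsion submodules of $X$. By Lemma
\ref{lemline}(1), each of them is $0$ or $X$.

(2) Otherwise some $k$-automorphism of $K$ would fix the isomorphism
class of $X$ and move $(t_0,t_1)$. This contradicts Lemma
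\ref{lemline}(2).

(3) The embedding preserves $\Hom$ and $\Ext^1$, so $V^*\Lo S\cong X$
in the larger model as well. Let $\widetilde S\subset S$ be a stable
submodule there. It is not one of the $E_i$. Since
$\Ext^1(E_i,E_j)=0$, the universal extension
$0\to\widetilde S\to S'\to\bigoplus E_{i,K}^{\mu_i}\to0$ lies in the
perpendicular category. The inclusion $\widetilde S\to S$ extends to
$S'\to S$, which is surjective because $S$ is stable in the smaller
model. Its kernel is a null submodule of $\bigoplus E_{i,K}^{\mu_i}$
lying in the perpendicular category, so it is zero. The $E_i$ are
acyclic, so $\widetilde S$ is a transform. The formula for $\mu_i$
follows from $\Hom(\widetilde S,E_{i,K})=0$.
\end{proof}

\section{Dominating discriminants}\label{secdisc}

\begin{definition}\label{defdom}
The \emph{discriminant} of a module $N$ over a model $(R,V)$ is
\[
\disc(N)=\dim_D\Tor_1^R(V^*,N)+\dim_D\Hom_{R,D}(V,N\otimes D).
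\]
It \emph{dominates} a transform $S$ \emph{with weight} $\lambda\ge0$ if
there are finite-dimensional acyclic $R$-modules $T_i$ and numbers
$b_i\ge0$ such that
\begin{enumerate}
\item $\chi_S=\lambda\kappa+\sum b_i\chi_{T_i}$, and
\item $\hom(S,N_K)\le\lambda\disc(N)+\sum b_i\hom(T_i,N)$ for every
finite-dimensional $R$-module $N$.
\end{enumerate}
\end{definition}

The name reflects an analogy, which is not used in the proofs. A
substitution of matrix variables multiplies the discriminant of the
trace form by the square of a Jacobian determinant; compare
\cite[Proposition 1.4(1)]{CPWZ}. Over $D$ the Jacobian matrix has
entries in $D\otimes D^{\mathrm{op}}$, and the two terms of $\disc$
account for the two factors. The lattices defined next play the part of
orders.

Put $\Omega=V'\otimes_DV^*$, an $(R',R)$-bimodule. A \emph{lattice} is
a finite-dimensional subbimodule $M\subset\Omega$ such that $\Omega/M$
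is acyclic over $R'$ and has flat dimension at most $1$ over $R$.

\begin{lemma}\label{lemlattice}
Every finite subset of $\Omega$ lies in a lattice.
\end{lemma}

\begin{proof}
If $R$ is hereditary, use Lemma \ref{lemfull}(3) to choose full
submodules one vertex at a time.

In a ruled model, $\Omega$ has a copy of $V'$ at each vertex. Choose a
large full submodule $B\supset P+Px$ and put $B_j=\sum_{i\le j}Bx^i$.
Each $B_j$ is full by Lemma \ref{lemfull}(2). Right multiplication by
$x$ maps $B_j/B_{j-1}$ onto $B_{j+1}/B_j$, so it is bijective for
$j\ge j_0$, say. For such $j$ the sequence
$0\to B_{j-1}\to B_j^2\to B_{j+1}\to0$ is exact.

Place $B_{j_0}$ and $B_{j_0+1}$ at the vertices of $\cO$ and $\cO(1)$.
The sequences $0\to\cO(i-1)\to\cO(i)^2\to\cO(i+1)\to0$ show that
$M\Lo(0,\cO(i))=B_{j_0+i}$ for $i\ge0$. Hence
$\Tor_1(\Omega/M,(0,\cE))=0$. At the remaining vertex place a large
full submodule containing the image of $M\otimes(0,\cE)$. Every module
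$N$ has a resolution
\[
0\to(0,W\otimes\cE)\to(W,W\otimes\cE)\oplus(0,\cN)\to N\to0
\]
whose middle term has projective dimension at most $1$. Therefore
$\Tor_2(\Omega/M,N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $P\subset V'$ be as in Lemma \ref{lemfull}, and put $I=V'/P$. Let
$\Delta$ be $k$, $K$ or $D$, and let $Y$ be an $(R',\Delta)$-bimodule
of finite dimension over $\Delta$. Put $\deg Y=-\chi(Y,P)$, so that
$\deg S_{\ell'}=2$ and $\deg V'=5$. If $Y$ is acyclic, then
$\RHom(Y,V'\otimes\Delta)=0$. Since $R'$ is hereditary, this gives
\begin{equation}\label{degree}\tag{2.2.1}
\hom(Y,I\otimes\Delta)=\deg Y\qquad\text{for acyclic }Y.
\end{equation}
Also, if a map of $R'$-modules becomes an isomorphism under
$V'^*\Lo-$, then its kernel and cokernel are acyclic.

For every lattice $M$ we have $\RHom_{R'}(M,V')=V$. The
finite-dimensional subspaces $\Hom(M,P)\subset V$ decrease as $M$
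grows, and their intersection is zero. By Lemma \ref{lemlattice} we may
therefore choose $M$ so that $\Hom(M,P)=0$ and so that the natural map
$S_{\ell'}\to V'\otimes_DX=\Omega\otimes_RS$ lifts to $M\otimes_RS$.
Put
\[
Z=\Hom_{R'}(M,I),\qquad \bar Z=\Ext^1_{R'}(M,P).
\]
Then $\bar Z$ is finite-dimensional, and $0\to V\to Z\to\bar Z\to0$ is
exact.

Let $G$ be $S$, $V$ or $T_i$. Then $\Tor_j(\Omega,G)=0$ for $j>0$, so
$\Tor_j(M,G)=0$ for $j>0$. By adjunction,
\[
\deg(M\otimes_RG)=\chi(G,\bar Z),\qquad
\Hom(G,Z\otimes\Delta)=\Hom(M\otimes_RG,I\otimes\Delta).
\]
We now make four estimates.

(i) The module $M\otimes T_i$ is acyclic, so
$\hom(T_i,Z)=\chi(T_i,\bar Z)$.

(ii) The map $S_{\ell'}\to M\otimes S$ has acyclic kernel and cokernel.
Applying \eqref{degree} to both gives
$\hom(S,Z_K)\ge\chi(S,\bar Z)-2$.

(iii) The multiplication $M\otimes_RV\to\Omega\otimes_RV=V'$ has
acyclic kernel and cokernel. The nonzero quotient bimodules of $V'$ are
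$V'$ and $(D,0)$, and neither is acyclic. So the map is onto, and its
kernel has degree $\sigma(\bar Z)-5$.

Moreover $\Hom_{R',D}(V',I\otimes D)=0$. Otherwise, composing with a
linear form on $D$ would give a nonzero finite-dimensional quotient of
$V'$ inside $I$. The arrow $a_0$ is surjective on such a quotient, so
it has $d>0$, which is impossible inside an acyclic module. Hence
$\hom(V,Z\otimes D)\le\sigma(\bar Z)-5$.

(iv) The module $\bar Z$ is a quotient of $\Ext^1_{R'}(\Omega,P)$,
which is a direct sum of copies of $V$. Nonzero endomorphisms of $V$
are bijective, so $\Hom_R(\bar Z,V)=0$. Hence
$\dim\Tor_1(V^*,Z)\le\dim\Tor_1(V^*,\bar Z)=d(\bar Z)$.

By (iii) and (iv), $\disc(Z)\le\kappa(\bar Z)-5$. All the functors in
Definition \ref{defdom}(2) are left exact and commute with directed
unions, so that inequality holds for $Z$. We obtain
\[
\chi(S,\bar Z)-2\le\lambda(\kappa(\bar Z)-5)+\sum b_i\chi(T_i,\bar Z)
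=\chi(S,\bar Z)-5\lambda.\qedhere
\]
\end{proof}

\section{The plane model}\label{secplane}

A transform in a plane model has dimension $(m,2m)$ for some $m\ge1$,
and then $\chi_S=\frac m3\kappa$.

\begin{proposition}\label{proplane}
Suppose that $\hom(S,N_K)\le ma/3$ for $a=1,2$ and every constant
module $N$ of dimension $(a,a)$ that is stable for the slope
$\dim N_1/\dim N_0$. Then the discriminant dominates $S$ with weight
$m/3$.
\end{proposition}

\begin{proof}
Since $\disc\ge\bar d+\bar\sigma$, it suffices to prove
\[
\hom(S,N_K)\le\tfrac m3\bigl(\bar d(N)+\bar\sigma(N)\bigr).
\]
We use induction on the dimension $(a,b)$ of $N$. The left side is
subadditive. The right side is additive on the slope-stable factors of
the Harder--Narasimhan filtration. So we may assume that $N$ is
slope-stable.

If $a/b\le1/2$, use \eqref{vanish}. Suppose that $a/b\ge2$, and write
$S=S_L$. Stability of $S$ means that no change of bases produces an
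$i\times(m-i)$ zero block in $L$ with $0<i<m$. So the transpose of $L$
also presents a stable nonconstant module. Applying \eqref{vanish} to
the transposes of $L$ and $N$ gives $\Ext^1(S,N_K)=0$. Thus
$\hom(S,N_K)=\frac m3\kappa(N)$, as required.

Now let $1/2<a/b<2$. We claim that it suffices to find a nonzero proper
submodule $N'$ with
\begin{equation}\label{goodsub}
d(N')\ge0,\qquad \sigma(N/N')\le0.
\end{equation}
Given such an $N'$, first replace it by its Harder--Narasimhan part
with slopes $\ge1/2$. Then enlarge it by the part of $N/N'$ with slopes
$>2$. The result is still nonzero and proper. All slopes of $N'$ and
$N/N'$ now lie in $[1/2,2]$, so $\bar d+\bar\sigma=d$ on $N'$, $N$ and
$N/N'$. The induction hypothesis gives the claim.

We use \cite[Theorem 3.3]{Sc2}: if $\Ext^1(Y,Y')=0$ for some
representations of dimensions $\beta$ and $\beta'$, then every
representation of dimension $\beta+\beta'$ has a subrepresentation of
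dimension $\beta$.

If $a<b$, take for $Y$ a sum of $b-a$ copies of the module of a line.
Take for $Y'$ a sum of $2a-b$ copies of the $(1,1)$-dimensional module
of a point off that line. This gives $N'$ of dimension $(b-a,2b-2a)$,
which satisfies \eqref{goodsub}. If $a>b$, transposition gives $N'$ of
dimension $(2b-a,2b-a)$, which also satisfies \eqref{goodsub}.

If $a=b\ge3$, some nonzero combination of the arrows has a kernel. So
there is a submodule of dimension $(1,2)$, and
$\sigma(N/N')=3-a\le0$. The cases $a=b\le2$ are the hypothesis.
\end{proof}

\section{The fibred models}\label{secfibred}

Let $S=(U,\cS)$ be a transform in a fibred model, and put $r=\dim U$.
If $r=0$, then $\cS$ is the sheaf of one point, which Lemma
\ref{lemtransform}(2) excludes. So $r>0$. Stability then says exactly
that there is an exact sequence of vector bundles on $C_K$
\[
0\to\cK\to U\otimes\cE\to\cS\to0,
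\]
that $\rho(\cS)=r$, and that each nonzero proper subspace $U'\subset U$
generates a subsheaf with $\rho>\dim U'$. The dual sequence
\[
0\to\cS^*\to U^*\otimes\cE^*\to\cK^*\to0
\]
has the same properties, because $\rho-\dim$ takes the same value on
$U'$ and on $U'^\perp$. Neither sequence is constant.

\begin{definition}
A \emph{system} is a finite-dimensional $k$-space $W$ with a linear map
$W\to H^0(\cE\otimes\cM)$, where $\cM$ is a coherent sheaf on $C$. It
is \emph{injective} if this map is injective. We always replace $\cM$
by the image $\cM_W$ of $W\otimes\cE^*$. Put
\[
d(W)=\dim W-\rho(\cM_W),\qquad
H(W)=\ker\bigl(U\otimes W\to H^0(\cS\otimes\cM)\bigr).
\]
Let $\bar d(W)$ be the maximum of $d$ on the subspaces of $W$. Call $W$
\emph{critical} if only $W$ attains it. \emph{Dual systems} are defined
in the same way from the dual sequence.
\end{definition}

A subspace $W'$ gives a quotient system $W/W'$ with sheaf
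$\cM/\cM_{W'}$. The function $d$ is additive, and $H(W)/H(W')$ embeds
in $H(W/W')$. Statements about systems apply equally to dual systems.

\begin{lemma}\label{lemcritical}
If $W'\subset W$ and $\bar d(W')=\bar d(W)$, then $H(W')=H(W)$.
\end{lemma}

\begin{proof}
After dividing by a subspace of $W'$ that attains the maximum, it
suffices to show that $\bar d(W)=0$ implies $H(W)=0$. An element of
$H(W)$ is a map of systems from $(U^*,\cK^*)$ to $(W,\cM)_K$. Apply the
proof of \eqref{vanish} to the generic fibres. It shows that if the map
is nonzero, then the generic fibre of $U^*\otimes\cE^*\to\cK^*$ is
constant. The kernel of this map is saturated, so the whole dual
sequence would be constant.
\end{proof}

Let $W_-$ be a system, $W_+$ a dual system, and
$B\colon W_+\times W_-\to k$ a bilinear form. Then $B$ induces a
pairing of $H(W_+)\subset U^*\otimes W_+$ with
$H(W_-)\subset U\otimes W_-$. Put
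\[
\Theta_S=\dim H(W_+)+\dim H(W_-)-(\text{rank of the pairing}).
\]
Equivalently, $\Theta_S$ is the maximum of $\dim J_++\dim J_-$ over
orthogonal subspaces $J_\pm\subset H(W_\pm)$. In the ruled and split
models, define $\Theta_T$ in the same way from the sequence
$0\to\cE_1\to\cE\to\cE_2\to0$.

\begin{lemma}\label{lemreduce}
Suppose that $\chi_S=\lambda\kappa+c\chi_T+\sum b_i\chi_{F_i}$ with
nonnegative coefficients, where $c=0$ in the conic model. Suppose also
that
\[
\Theta_S\le\lambda\bigl(\bar d(W_+)+\bar d(W_-)\bigr)+c\,\Theta_T
\]
for all injective $W_\pm$ and all $B$. Then the discriminant dominates
$S$ with weight $\lambda$.
\end{lemma}

\begin{proof}
Let $N=(W,\cM\oplus\cL[1])$. Let $W_0$ be the kernel of
$W\to\Hom(\cE,\cM)$, and put $N^0=(W_0,\cL[1])$. Then $W_+=W/W_0$ is an
injective dual system. Serre duality pairs $W$, through
$W\to\Ext^1(\cE,\cL)$, with $H^0(\cE\otimes\cL^*\otimes\omega_C)$. The
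annihilator $W_-$ of $W_0$ is an injective system, and the pairing
induces a form $B$ on $W_+\times W_-$.

Let $G=(U_G,\cA)$ be $S$, $T$ or $V$, and extend scalars in $N$
accordingly. By \eqref{triangle}, $\Ext^2(G,N^0)=0$, and
$\Ext^1(G,N^0)$ is the cokernel of
\[
(U_G^*\otimes W_0)\oplus\Ext^1(\cA,\cL)\to U_G^*\otimes\Ext^1(\cE,\cL).
\]
Its dual is the kernel of
$U_G\otimes W_-\to H^0(\cA\otimes\cL^*\otimes\omega_C)$.

For $G=S$ this kernel is $H(W_-)$, and $\Hom(S,N/N^0)=H(W_+)$. The
connecting map lifts $U\to W_+$ to $W$ and takes the component in
$\Ext^1(\cE,\cL)$, so it is the pairing induced by $B$. The same holds
for $T$. Hence
\[
\hom(S,N_K)=\chi(S,N^0)+\Theta_S,\qquad
\hom(T,N)=\chi(T,N^0)+\Theta_T.
\]
For $G=V$, a subspace $W'\subset W_-$ maps into a $D$-space of
dimension $\rho(\cM_{W'})$. So the kernel has dimension at least
$\bar d(W_-)$, and
\[
\hom(V,N\otimes D)\ge\sigma(N^0)+\bar d(W_-).
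\]
Finally, $\dim\Tor_1(V^*,N)\ge\bar d(N)\ge d(N^0)+\bar d(W_+)$ and
$\hom(F_i,N)\ge\chi(F_i,N^0)$. Together these give Definition
\ref{defdom}(2).
\end{proof}

We verify the hypothesis on $\Theta_S$ in three situations.

\begin{lemma}\label{lemconic}
In the conic model, $\dim H(W)\le\frac r2\bar d(W)$ for every injective
system or dual system $W$.
\end{lemma}

\begin{proof}
Use induction on $\dim W$. By Lemma \ref{lemcritical} we may assume
that $W$ is critical and nonzero. A surjection $\cM\to\cO_c$ gives a
nonzero map $W\to\cE_c$, with kernel $W'$. Then
$\bar d(W')<\bar d(W)$, and $H(W)/H(W')$ embeds in the fibre $\cK_c$,
which has dimension $r/2$.
\end{proof}

In a ruled model, a \emph{point} $p$ is a line in a fibre $\cE_c$ with
$c\in C(k)$. Its \emph{multiplicity} is
\[
\mu(p)=\dim\ker(U\otimes p\to\cS_c).
\]
The line $p^\perp$ has the same multiplicity for the dual sequence,
since $U\otimes p$ and $\cK_c$ both have half the dimension of
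$U\otimes\cE_c$.

\begin{lemma}\label{lemruled}
In a ruled model, suppose that $\mu(p)\le r/2$ for every point $p$. If
$e=0$, suppose also that $h^0(\cK)\le r/2$ and $h^0(\cS^*)\le r/2$.
Then $\dim H(W)\le\frac r2\bar d(W)$ for every injective system or dual
system $W$.
\end{lemma}

\begin{proof}
As before, assume that $W$ is critical and nonzero, and let $W'$ be the
kernel of a map $W\to\cE_c$ coming from a surjection $\cM\to\cO_c$. Now
$\dim H(W)/H(W')\le r$. If $\bar d(W')\le d(W)-2$, we are done by
induction.

Otherwise choose $W''\subset W'$ with $d(W'')=d(W)-1$, and put
$Q=W/W''$. Then $d(Q)=1$, proper subspaces of $Q$ have $d\le0$, and the
sheaf $\cM_Q$ is nonzero. It suffices to show that $\dim H(Q)\le r/2$.
By Lemma \ref{lemcritical}, any map of systems that is nonzero on $Q$
is injective on $H(Q)$.

If some surjection $\cM_Q\to\cO_c$ carries $Q$ into a line
$p\subset\cE_c$, then $\dim H(Q)\le\mu(p)$. If not, then on the ruled
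surface $\pi\colon\PP(\cE)\to C$ there is an exact sequence
\[
0\to\cL\to Q\otimes\cO\to\pi^*\cM_Q(1)\to0.
\]
The sheaf $\cL$ is invertible, because $d(Q)=1$ and $\pi^*\cM_Q$ has
homological dimension at most $1$. Its degree on the fibres is $-n$,
where $n=\rk\cM_Q$. Twisting and pushing forward gives
\[
R^1\pi_*\cL(-1)\cong\cM_Q,\qquad
R^1\pi_*\cL(-2)\cong Q\otimes R^1\pi_*\cO(-2).
\]
The first isomorphism shows that $n\ge1$. The second shows that
$\operatorname{Sym}^n\cE$ is a twist of a trivial bundle, so $e=0$. It
then shows that $\cL=\cO(-n)$, so $\cM_Q$ is trivial. A surjection
$\cM_Q\to\cO$ maps $Q$ to the system $H^0(\cE)$. Hence
$\dim H(Q)\le h^0(\cK)$.
\end{proof}

\begin{lemma}\label{lemsplit}
In a ruled or split model, suppose that $U\otimes\cE_1\to\cS$ has the
same rank $r_1\le r/2$ at all $k$-points of the support of $\cE_1$. Put
$r_2=r-r_1$. Then, for injective $W_\pm$ and all $B$,
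\[
\Theta_S\le r_1\bigl(\bar d(W_+)+\bar d(W_-)\bigr)+(r_2-r_1)\Theta_T.
\]
\end{lemma}

\begin{proof}
The dual sequence satisfies the same hypothesis, with $\cE_2^*$ in
place of $\cE_1$. So the two sides play symmetric roles. We use
induction on $\dim W_++\dim W_-$. Passing to subspaces does not
increase $\Theta_T$. By Lemma \ref{lemcritical} we may assume that both
$W_\pm$ are critical.

Suppose that the projection of $W_-$ generates a nonzero subsheaf
$\cX\subset\cE_2\otimes\cM$. A surjection $\cX\to\cO_c$ gives a nonzero
linear form $\xi$ on $W_-$. The image of $\cK$ in $U\otimes\cE_2$ lies
in $\cK_2\otimes\cE_2$ for a subbundle $\cK_2\subset U\otimes\cO$ of
rank $r_1$. An element of $H(W_-)$ projects to a section of
\[
(U\otimes\cX)\cap(\cK_2\otimes\cE_2\otimes\cM)=\cK_2\otimes\cX.
\]
So $1\otimes\xi$ has rank at most $r_1$ on $H(W_-)$. Replacing $W_-$ by
$\ker\xi$ lowers $\bar d$, and lowers $\Theta_S$ by at most $r_1$. We
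are done in this case.

We may therefore assume that $W_-$ is a generating space of sections of
a sheaf $\cM_-=\cE_1\otimes\cM$, and likewise for $W_+$ and a sheaf
$\cM_+$. Then
\[
\Theta_T=\dim W_++\dim W_--\rk B.
\]
Dividing $\cM_\pm$ by a simple subsheaf that meets $W_\pm$ in zero can
only increase $\Theta_S$, and does not change the right side. So we may
assume that every simple subsheaf is spanned by an element of $W_\pm$.

Let $0\ne v\in W_-$ generate a subsheaf isomorphic to $\cO$ or $\cO_c$.
Then $W_-/kv$ is injective. By \emph{reduction at $v$} we mean passing
to $(v^\perp,W_-/kv)$. This lowers $\Theta_T$ by $1$. Orthogonal
subspaces $J_\pm$ induce orthogonal subspaces for the reduced pair. The
dimension lost is
\begin{equation}\label{loss}
\dim\bigl(1\otimes B(-,v)\bigr)J_+\;+\;\dim\bigl(J_-\cap(U\otimes v)\bigr).
\end{equation}
This is at most $r$, because the two spaces are orthogonal subspaces of
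$U^*$ and $U$.

Suppose that one of the sheaves, say $\cM_-$, has torsion. Reduce at a
vector $v$ spanning a simple subsheaf. Then $\bar d(W_-)$ drops. If
$v^\perp=W_+$, the loss \eqref{loss} is at most $r_2=r_1+(r_2-r_1)$.
Otherwise $\bar d(W_+)$ drops too, and the loss is at most
$r=2r_1+(r_2-r_1)$. The induction applies in both cases.

Suppose that neither sheaf has torsion and that, say, $W_+\ne0$. A
surjection $\cM_+\to\cO_c$ gives a nonzero form $\xi$ on $W_+$, and
$1\otimes\xi$ has rank at most $r_2$ on $H(W_+)$. If $\xi=B(-,v)$ for
some $v$, reduce at $v$. Since $d(kv)=0$, the second term of
\eqref{loss} vanishes and $\bar d(W_-)$ does not increase. If there is
no such $v$, replace $W_+$ by $\ker\xi$. In both cases $\bar d(W_+)$
and $\Theta_T$ drop, while $\Theta_S$ drops by at most $r_2$.
\end{proof}

\section{Reduction of the degree}\label{secproof}

In this section all models belong to tame frames. Define the
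\emph{degree} of a transform to be $m/3$ in a plane model and $r/2$ in
a ruled model.

\begin{proposition}\label{proredplane}
If a plane model has a transform with $m\ge2$, then some ruled model
has a transform of smaller degree.
\end{proposition}

\begin{proof}
By Theorem \ref{thmC} and Proposition \ref{proplane}, there is a
slope-stable module $N$ of dimension $(a,a)$ with $a\le2$ and
$\mu:=\hom(S,N_K)>ma/3$. A change of basis of the arrows is a tame
change of frame.

If $a=1$, we may assume that $a_0=a_1=0$ on $N$. Under the embedding
(a), $\Hom(S,T_K)=\Hom(S,N_K)$. Lemma \ref{lemtransform}(3) gives a
transform with $r=m-\mu<2m/3$, as required.

Suppose that $a=2$. By stability, the annihilator of the span of the
three arrows contains no matrix of rank one. It is therefore spanned by
an invertible matrix. So we may assume that the arrows are $E_{21}$,
$E_{22}-E_{11}$ and $E_{12}$. The formulas in (b) then give
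$\Hom(S,E_K)=\Hom(S,N_K)$. The image of $S$ under (b) has the dimension
vector of $(E\oplus F)^m$. Put $\lambda=m-\mu<m/3$. By Lemma
\ref{lemtransform}(3) and \eqref{kappa}, the conic model has a
transform with $r=2\lambda$ and
\[
\chi_{\widetilde S}=\lambda\kappa+(m-3\lambda)\chi_F.
\]
By Lemmas \ref{lemreduce} and \ref{lemconic} it is dominated with
weight $\lambda$. As $r>0$, we have $\lambda\ge1$. This contradicts
Theorem \ref{thmC}.
\end{proof}

Now let $S$ be a transform in a ruled model. Its dimension vector is
that of $T^r\oplus F^{\deg\cS}$, so
\[
\chi_S=\tfrac r2\kappa+b\chi_F,\qquad
b=\deg\cS-r-\tfrac r2\deg\cE.
\]
We may replace $\cE$ by any constant bundle with the same generic
fibre, and $\cS$ by the image of $U\otimes\cE$. After a twist and a
change of basis of $k(x)^2$, this is the ruled model of another tame
frame. We again get a transform, with the same $r$, since stability and
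$V^*\Lo S$ are unaffected by changes at finitely many $k$-points.
Twisting does not change $b$. Enlarging $\cE$ by a simple pole in the
direction of a point $p$ raises $\deg\cS$ by $r-\mu(p)$, and so changes
$b$ by $r/2-\mu(p)$.

\begin{lemma}\label{lemminimal}
\begin{enumerate}
\item If $U\otimes\cO(e)\to\cS$ has generic rank $r_1$, then
$\deg\cS\ge er_1+2(r-r_1)$.
\item The bundle $\cE$ can be chosen so that $\mu(p)\le r/2$ for every
point $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cS_1$ be the saturation of the image. Since
$\Hom(T_K,S)=0$, the space $U$ embeds in $H^0(\cS_1(-e))$. This bundle
is generically generated by sections, so $\deg\cS_1(-e)\ge r-r_1$.
Since $\Hom(S,T_K)=0$, the globally generated bundle $\cS/\cS_1$ has no
trivial summand. So its degree is at least $r-r_1$.

(2) The points with $\mu(p)>r/2$ form a closed subset $\Gamma$ of the
ruled surface. It meets each fibre at most once, as $\dim\cK_c=r$.

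Suppose that $\Gamma$ is infinite. Then it contains a section. Choose
the basis of $k(x)^2$ so that this section is $\cE_1$; then $r_1<r/2$.
Enlarge $\cE_1$ at finitely many points until the image of
$U\otimes\cE_1$ is saturated at every $k$-point. Lemma \ref{lemsplit}
now applies, and
\[
\chi_S=r_1\kappa+(r-2r_1)\chi_T+\bigl(\deg\cS-(e+2)r_1\bigr)\chi_F.
\]
The last coefficient is positive by (1), and $r_1\ge1$ because
$\Hom(T_K,S)=0$. This contradicts Lemma \ref{lemreduce} and Theorem
\ref{thmC}. So $\Gamma$ is finite.

Over each point $c$ below $\Gamma$, keep enlarging $\cE$ at a point of
multiplicity greater than $r/2$. Each step lowers $b$ by at least
$1/2$. Suppose that the process does not stop. No step undoes the
previous one, so the successive completions at $c$ have bases
$\zeta^{-j}\epsilon_1,\epsilon_2$, where $\zeta$ is a local parameter.
Let $r_1$ be the generic rank of $U\otimes\epsilon_1$ in $\cS$. After
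$j$ steps, $b=j(r_1-r/2)+O(1)$, so $r_1<r/2$. The minors defining
$\Gamma$ then vanish on the formal section $\epsilon_1$, which is
defined over $k$. This contradicts the finiteness of $\Gamma$.
\end{proof}

\begin{proposition}\label{proredruled}
For every transform in a ruled model, some plane or ruled model has a
transform of smaller degree.
\end{proposition}

\begin{proof}
Choose $\cE$ as in Lemma \ref{lemminimal}(2). We claim that $b<0$.

Suppose that $b\ge0$. Since $r/2>2/5$, Theorem \ref{thmC} and Lemma
\ref{lemreduce} show that the hypothesis of Lemma \ref{lemruled} fails.
So $e=0$, and one of $h^0(\cS^*)$, $h^0(\cK)$ exceeds $r/2$. Put
$r'=\deg\cS=r+b$. Then $S$ is a representation
$U\rightrightarrows X_0\leftleftarrows X_1$ of dimension $(r,r+r',r')$.
Under the embedding (c),
\[
\hom(S,T'_K)=h^0(\cS^*),\qquad \hom(S,T_K)=r'-r+h^0(\cK).
\]
By Lemma \ref{lemtransform}(3), the split model has a transform
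$\widetilde S$ whose two bundles have ranks $r-h^0(\cS^*)$ and
$r-h^0(\cK)$, and degrees $r'$ and $r$. Number the components so that
the ranks are $r_1\le r_2$, and let $n_1,n_2\ge r$ be the degrees. Then
$r_1<r/2$, and $r_1\ge1$ because $\widetilde S$ is not constant. By
\eqref{kappa},
\[
\chi_{\widetilde S}=r_1\kappa+(r_2-r_1)\chi_T
+(n_1-2r_1)\chi_{F_1}+(n_2-2r_1)\chi_{F_2}.
\]
Lemmas \ref{lemreduce} and \ref{lemsplit} now contradict Theorem
\ref{thmC}. This proves the claim.

In Lemma \ref{lemminimal}(1) we have $r_1\ge r/2$ by our choice of
$\cE$, and that lemma gives $b\ge(e-2)(r_1-r/2)$. Hence $e\le1$.

If $e=0$, exchange $x$ and $y$. This replaces $r$ by $r+b<r$. If $e=1$,
the universal extension of $S$ by copies of $T$ lies in $T^\perp$. It
is a module $N$ over the plane model with $V^*\Lo N\cong X$ and
$\dim N_1=\deg\cS=3r/2+b$. Lemma \ref{lemtransform}(1) gives a
transform with $m<3r/2$.
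\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Degrees are positive multiples of $1/6$. By Lemma
\ref{lemtransform}(1) and Propositions \ref{proredplane} and
\ref{proredruled}, some plane model has a transform with $m=1$. So
there are a tame frame $(x,y)$ and a moving line $\ell=c_0+c_1x+c_2y$
with $X_\ell\cong X$. By Lemma \ref{lemline}(2), the point
$[c_0:c_1:c_2]$ is fixed by the Galois group of $K/k(t_0,t_1)$. We may
thus take the $c_i$ to be coprime polynomials in $t_0,t_1$. The space
$\Hom(X,X_\ell)$ is one-dimensional, so the isomorphism can be defined
over $k(t_0,t_1)$.

We first show that the $c_i$ have degree at most $1$. Let $n$ be their
largest total degree. For this step substitute $t_1\mapsto t_1+at_0$
with general $a\in k$, so that $\ell$ has degree $n$ in $t_0$ and
$\ell'$ has degree $1$. Let $\Delta$ be the Ore quotient field of
$D[t_1]$. For an irreducible $p\in k(t_1)[t_0]$, the ring
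$\Delta[t_0]/(p)$ is a domain by (F3), and hence a skew field. The
images of $\ell$ and $\ell'$ in it are nonzero. So $p$ acts bijectively
on $\Delta[t_0]/\Delta[t_0]\ell$ and on
$\Delta[t_0]/\Delta[t_0]\ell'$. These two modules are therefore
isomorphic. Their dimensions over $\Delta$ are $n$ and $1$, so $n=1$.

Thus $\ell=t_0z_0+t_1z_1+z_2$ with $z_i\in k+kx+ky$. The $z_i$ are
linearly independent by Lemma \ref{lemtransform}(2). After a tame
change of frame we have $\ell=t_0+t_1x+y$.

Let $Y$ and $Y'$ be the quotients of $D[t_0,t_1]$ by the left ideals
generated by $\ell$ and $\ell'$. Both are free of rank one over
$D[t_1]$ and torsion-free over $k[t_0,t_1]$. Clearing denominators
gives maps $\psi\colon Y'\to Y$ and $\psi'\colon Y\to Y'$ whose
composite is a nonzero element of $k[t_0,t_1]$.

Let $p$ be an irreducible factor of this element. Put
$B=k[t_0,t_1]/(p)$, with fraction field $Q$. The element $\ell$ is
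invertible modulo each maximal ideal of $B$, so right multiplication by
$\ell$ is bijective on $D\otimes(Q/B)$. Hence
$Y/pY=(D\otimes Q)/(D\otimes Q)\ell$. After embedding $Q$ in $K$ and
extending scalars, this is the module of a moving line. The same holds
for $Y'$. The composite $\psi'\psi$ vanishes modulo $p$, so by Lemma
\ref{lemline}(1) one of $\psi,\psi'$ vanishes modulo $p$. We can divide
that map by $p$.

Repeating this, we make $\psi$ an isomorphism. Then $u=\psi(1)$ is a
unit of $D[t_1]$, so $u\in D^\times$. Compatibility with $t_0$ gives
$(t_1x'+y')u=u(t_1x+y)$. Therefore $x'=uxu^{-1}$ and $y'=uyu^{-1}$, and
the frame $(x',y')$ is tame.
\end{proof}

\section{Consequences and comments}\label{seccomments}

Let $k=\mathbb C$. A word $w$ in the elementary automorphisms can also
be read in commuting variables, where it defines a Cremona
transformation $\bar w$. By the Noether--Castelnuovo theorem, every
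Cremona transformation arises in this way. Usnich's theorem \cite{Us}
says that $w$ is inner whenever $\bar w$ is the identity. He proves
this in a localization of $\mathbb C\langle x,y\rangle$ that maps to
$D$, so it holds in $D$.

\begin{proof}[Proof of Theorem \ref{thmB}]
By Usnich's theorem, $\bar w\mapsto w$ is a homomorphism from the
Cremona group to $\Out(D)$. It is surjective by Theorem \ref{thmA}.
Suppose that $w$ is conjugation by $u$. For suitable $n$, the element
$u$ is defined and invertible on a general pair of $n\times n$ matrices
\cite{Am}. So $\tr w(x)=\tr x$ and $\tr w(y)=\tr y$ wherever $w$ is
defined. Evaluating at a general pair of scalar matrices shows that
$\bar w$ is the identity.
\end{proof}

A substitution that is birational on matrices of every size need not
be an automorphism of $D$.

\begin{example}
The map $(x,y)\mapsto(x,xy+yx)$ is birational on pairs of $n\times n$
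matrices for every $n$. Suppose that it defined an automorphism of $D$.
By Theorem \ref{thmA} it would agree with a word $w$ up to conjugation.
Traces at scalar matrices give $\bar w=(x,2xy)$. So $xy+yx$ would be
conjugate to $2xy$. This is false, because the squares of these
elements have different traces on general matrices of size at least $2$.
\end{example}

Our estimates rely on $D$ having two generators. We end with the first
question that arises for more generators.

\begin{question}
Let $\phi$ be an automorphism of the free skew field on $n\ge3$
generators. After composing $\phi$ with an inner automorphism, can one
arrange that $\phi$ and $\phi^{-1}$ are both defined at a general point
of $k^n$?
\end{question}

\end{document}
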